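\documentclass[11pt,a4paper]{elsarticle}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=27mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\normm}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\ip}[2]{\langle#1,\,#2\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}

\begin{document}

\begin{frontmatter}

\title{Well-posedness of the 3D Primitive Equations with Only Vertical Dissipation in Sobolev Spaces}
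\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the three-dimensional primitive equations between two no-slip walls, with viscosity and diffusivity acting only in the vertical direction. Systems of this type lose one horizontal derivative, and in three dimensions they have been solved only for analytic data. We prove local well-posedness in Sobolev spaces, with a fixed loss of horizontal derivatives, for stably stratified data of large Richardson number. Small Sobolev perturbations of the stratified state of rest give global solutions that decay exponentially. The proof combines the auxiliary functions from the Gevrey theory of the Prandtl equation with a wave action multiplier. The hyperbolic structure of the equations for these functions allows the vertical dissipation to absorb the remaining loss.
\end{abstract}

\begin{keyword}
Primitive equations, vertical viscosity, stable stratification, global well-posedness, auxiliary functions, loss of derivative
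\MSC[2020] 35Q35, 35Q86, 76D03, 76D50
\end{keyword}

\end{frontmatter}

\tableofcontents

\section{Introduction and main results}

We study the primitive equations of a stratified fluid when all the dissipation is vertical. Let the fluid occupy the layer $\Omega=\{(x,z);\ x\in\R^2,\ 0<z<1\}$. Write $u\in\R^2$ and $w$ for the horizontal and vertical velocities, $p$ for the pressure and $b$ for the buoyancy. With $\nabla=\nabla_x$, the equations read
\begin{equation}\label{pe}
\left\{
\begin{aligned}
&(\p_t+u\cdot\nabla+w\p_z-\nu\p_z^2)u+fu^\perp+\nabla p=0,\\
&(\p_t+u\cdot\nabla+w\p_z-\kappa\p_z^2)b=0,\\
&\p_zp=b,\qquad \nabla\cdot u+\p_zw=0,\\
&(u,w)|_{z=0,1}=0,\qquad b|_{z=0}=0,\qquad b|_{z=1}=N^2,\\
&(u,b)|_{t=0}=(u_0,b_0).
\end{aligned}
\right.
\end{equation}
Here $\nu,\kappa,N>0$, and $f\in\R$ is the Coriolis parameter. System \eqref{pe} is the formal limit of the Navier--Stokes--Boussinesq equations in a thin layer when the viscosity is isotropic, since the horizontal dissipation is then smaller than the vertical one by the square of the aspect ratio. As in the Prandtl equation, the vertical velocity
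\[
w=-\int_0^z\nabla\cdot u\,d\tilde z
\]
costs one horizontal derivative. So does the hydrostatic pressure gradient, and no horizontal smoothing is available to compensate.

In the presence of horizontal viscosity the primitive equations are well understood. Global strong solutions were obtained by Cao--Titi \cite{CT}, for no-slip conditions by Kukavica--Ziane \cite{KZ}, and with horizontal dissipation alone by Cao--Li--Titi \cite{CLT}. We refer to \cite{LT,LWD} for recent two-dimensional results with fractional horizontal dissipation or without thermal diffusion.

Much less is known when the dissipation is vertical. For a homogeneous fluid, \eqref{pe} becomes the hydrostatic Navier--Stokes system, which Renardy \cite{Re} showed to be linearly ill-posed in Sobolev spaces around certain shear flows. For data that are analytic in $x$, global small solutions in 2D were constructed by Paicu--Zhang--Zhang \cite{PZZ} and, with temperature, by Aarach--Ngo \cite{AN}. Local analytic solutions in 3D were constructed by Lin--Liu--Titi \cite{LLT}. For convex data, G\'erard-Varet--Masmoudi--Vicol \cite{GMV} reached the Gevrey index $9/8$, and this was raised to $3/2$ in \cite{GIM,WW}. The cancellation due to convexity is two-dimensional. To our knowledge, no well-posedness result outside the analytic class has appeared for the 3D equations with only vertical dissipation.

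On the other hand, the natural structural condition for a geophysical flow is stable stratification, measured by the Richardson number
\[
\mathrm{Ri}=\p_zb/|\p_zu|^2 .
\]
By the theorem of Miles \cite{Mi} and Howard \cite{Ho}, an inviscid shear flow with $\mathrm{Ri}\ge1/4$ has no growing mode. Bianchini--Coti Zelati--Ertzbischoff \cite{BCE} proved that the inviscid primitive equations are ill-posed near some stably stratified flows with smaller Richardson number. Bianchini--Duch\^ene \cite{BD} obtained Sobolev solutions for stably stratified data with the help of a horizontal thickness diffusivity. Inviscid stability does not decide the behavior of \eqref{pe}. Indeed, viscosity can destabilize flows with $\mathrm{Ri}>1/4$, cf.\ Miller--Lindzen \cite{ML}. Moreover, at horizontal frequency $k$, the viscous layers at the walls and at the critical levels act at the rates $|k|^{1/2}$ and $|k|^{2/3}$. Both rates are unbounded, so a Sobolev estimate has to determine the sign of these effects.

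In this paper we show that \eqref{pe} is well-posed in Sobolev spaces when the Richardson number is large, and globally so near the state of rest. Our starting point is the method of Li--Xu--Yang \cite{LXY} for a magnetic Prandtl model, which builds on Dietert--G\'erard-Varet \cite{DG} and Li--Masmoudi--Yang \cite{LMY}. There, two auxiliary functions cancel the term containing the normal velocity, their equations have a hyperbolic structure of second order in the Prandtl operator, and a damping term makes the estimate global. We use these three ingredients as well. The difference is that the pressure is now an unknown, and that the hyperbolic structure is used to trade horizontal derivatives for vertical ones, so that no Gevrey radius is needed.

The change of variables $t'=\nu t$, $x'=\nu x/N$, $u=Nu'$, $w=\nu w'$, $(p,b)=N^2(p',b')$ preserves $\mathrm{Ri}$ and replaces $(\nu,N,\kappa,f)$ by $(1,1,\kappa/\nu,f/\nu)$. We therefore take $\nu=N=1$, and set $b=z+\theta$ and $V=(u,\theta)$. The pressure is removed by the orthogonal projection
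\[
\Pi(u,\theta)=\Big(u-\nabla\Delta^{-1}\nabla\cdot\int_0^1u\,dz,\ \theta\Big),\qquad \Delta=\Delta_x .
\]
With $w=-\int_0^z\nabla\cdot u\,d\tilde z$, put
\[
\Lambda V=\Pi\Big(-\p_z^2u+fu^\perp+\nabla\int_0^z\theta\,d\tilde z,\ -\kappa\p_z^2\theta+w\Big),\qquad
\cQ(V,V')=\Pi\big(u\cdot\nabla V'+w\p_zV'\big).
\]
Then \eqref{pe} is equivalent to
\begin{equation}\label{main}
\left\{
\begin{aligned}
&\cP(V):=\p_tV+\Lambda V+\cQ(V,V)=0,\\
&\Pi V=V,\qquad V|_{z=0,1}=0,\qquad V|_{t=0}=V_0=(u_0,\theta_0).
\end{aligned}
\right.
\end{equation}

\medskip
\noindent{\bf Notations.} We write $\p=(\p_t,\nabla)$, so that $\p^\alpha$ contains no vertical derivative. For a time interval $I$ we set $H^{m,j}(I)=H^m\big(I\times\R^2;H^j(0,1)\big)$, and we omit $I$ when $I=\R$. The Hermitian product of $L^2=L^2(\R\times\Omega)$ is denoted by $\ip{\cdot}{\cdot}$. The walls are the planes $z=0$ and $z=1$, and $\langle t\rangle=(1+|t|^2)^{1/2}$.

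\begin{definition}\label{defdata}
The space $Z^m$ consists of the functions $V_0$ on $\Omega$ with
\[
\norm{V_0}_{Z^m}^2=\sum_{2|\alpha|+j\le2m}\norm{\p_x^\alpha\p_z^jV_0}_{L^2(\Omega)}^2<+\infty .
\]
Thus $H^{2m}(\Omega)\subset Z^m\subset H^m(\Omega)$. For $V_0\in Z^m$ with $m\ge3$, the time derivatives at $t=0$ prescribed by \eqref{main} are
\[
V^{[0]}=V_0,\qquad V^{[j+1]}=-\Lambda V^{[j]}-\sum_{i=0}^j\binom ji\cQ\big(V^{[i]},V^{[j-i]}\big)\in Z^{m-j-1}.
\]
We call $V_0\in Z^m$ compatible if $\Pi V_0=V_0$ and $V^{[j]}$ vanishes on the walls for $0\le j\le m-3$.
\end{definition}

In the following statements $r$ and $m_0=11r+18$ are absolute integers, which are fixed in the proof.

\begin{theorem}[Local well-posedness]\label{thmloc}
For any $\kappa>0$, $f\in\R$ and $A\ge1$ there is $R_0>0$ with the following property. Let $m\ge m_0$, let $V_0\in Z^m$ be compatible, and suppose that $b_0=z+\theta_0$ satisfies
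\begin{equation}\label{ri}
A^{-1}\le\p_zb_0\le A,\qquad \p_zb_0\ge R_0|\p_zu_0|^2\qquad\text{in }\Omega .
\end{equation}
Then \eqref{main} has a solution $V\in H^{m-r-3,3}(0,T)$, where $T>0$ depends only on $\kappa,f,A$ and an upper bound for $\norm{V_0}_{Z^{m_0}}$. The solution is unique in $H^{r,3}(0,T)$. For two such data with the same upper bound,
\begin{equation}\label{lip}
\norm{V-V'}_{H^{r,3}(0,T)}\le C\norm{V_0-V_0'}_{Z^{m_0}} .
\end{equation}
\end{theorem}

\begin{theorem}[Global well-posedness]\label{thmglob}
For any $\kappa>0$ and $f\in\R$ there are $\eps_0,\sigma,C>0$ with the following property. Let $m\ge m_0$ and let $V_0\in Z^m$ be compatible, with
\[
\norm{V_0}_{Z^{m_0}}\le\eps_0 .
\]
Then \eqref{main} has a global solution with $e^{\sigma t}V\in H^{m-r-3,3}(0,+\infty)$, and
\[
\norm{e^{\sigma t}V}_{H^{m_0-r-3,3}(0,+\infty)}\le C\norm{V_0}_{Z^{m_0}} .
\]
It is unique in $H^{r,3}(0,T)$ for every $T$, and \eqref{lip} holds with $T=+\infty$.
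\end{theorem}

\begin{remark}
The number $R_0$ does not depend on any Sobolev norm of the data, so Theorem \ref{thmloc} allows large data. Since $T$ and $\eps_0$ do not depend on $m$, data in $\bigcap_mZ^m$ that are compatible to all orders give smooth solutions. The same proof applies in 2D. We do not identify the best $R_0$, and in particular we do not claim that it equals $1/4$. We have not tried to minimize $r$. The positivity of both $\nu$ and $\kappa$ is essential in the argument.
\end{remark}

\begin{remark}
The sign of the stratification matters even for small data. If $f=0$ and the state of rest $b=z$ is replaced by $b=-z$, then the linearized operator at frequency $k$ is self-adjoint, with the quadratic form $2\,\mathrm{Re}\int w\bar\theta-\int|\p_zu|^2-\kappa\int|\p_z\theta|^2$. The choice $u=ik|k|^{-1}a'(z)$, $\theta=a(z)$ with $a\in C_c^\infty(0,1)$ gives a growth rate of at least $c|k|-C$.
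\end{remark}

\section{A priori estimates}\label{secapri}

Fix $\kappa,f$ and $A$. It is convenient to work on the whole time axis with a source term. The initial data will be introduced in Section \ref{secex}. Given $\sigma>0$, let $X^m$ and $Y^m$ be the spaces of $\R^3$-valued functions that are supported in $t\ge-1$, are invariant under $\Pi$, and have finite norms
\[
\norm{V}_{X^m}=\norm{e^{\sigma t}V}_{H^{m,3}},\qquad \norm{F}_{Y^m}=\norm{e^{\sigma t}F}_{H^{m,1}} .
\]
The elements of $X^m$ are also required to vanish on the walls. The intersections $X^\infty$ and $Y^\infty$ are dense in these spaces. Given $\delta_0\in(0,1)$, we call $V=(u,\theta)$ \emph{admissible} if
\begin{equation}\label{adm}
\norm{\p_zu}_{L^\infty}<\delta_0,\quad
\frac1{2A}<\inf(1+\p_z\theta)\le\sup(1+\p_z\theta)<2A,\quad
\int_\R\norm{\nabla u(t)}_{L^\infty}dt<1 .
\end{equation}
These conditions define an open convex subset of $X^m$ for $m\ge3$. They are preserved under multiplication by a function $\chi(t)$ with values in $[0,1]$. An admissible function need not solve any equation.

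\begin{theorem}\label{thmtame}
There are an absolute integer $r$, and numbers $\delta_0,\sigma>0$ depending only on $\kappa,f,A$, such that the following holds. If $V\in X^\infty$ is admissible and $\norm V_{X^r}\le K_0$, then for all $W\in X^\infty$ and $m\ge0$,
\begin{align}
\norm W_{X^m}&\le C_{m,K_0}\big(\norm{\cP'(V)W}_{Y^{m+r}}+\norm V_{X^{m+r}}\norm{\cP'(V)W}_{Y^r}\big),\label{tame}\\
\norm V_{X^m}&\le C_{m,K_0}\norm{\cP(V)}_{Y^{m+r}} .\label{nonl}
\end{align}
Moreover, if $V,V'\in X^r$ are admissible and $\cP(V)=\cP(V')$ for $t<T$, then $V=V'$ for $t<T$.
\end{theorem}

\subsection{The method and the auxiliary functions}

Let $V=(u,\theta)\in X^\infty$ be admissible, and set
\[
D=\p_t+u\cdot\nabla,\qquad U=\p_zu,\qquad B=1+\p_z\theta .
\]
We do not include $w\p_z$ in $D$, because the vertical dissipation makes it a lower order term. After conjugation by $e^{\gamma t}$, the principal part of the linearized system for $W=(v,\vartheta)$ is
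\begin{equation}\label{lin}
\left\{
\begin{aligned}
&(\gamma+D)v-\p_z^2v+fv^\perp+U\omega+\nabla q=F_1,\\
&(\gamma+D)\vartheta-\kappa\p_z^2\vartheta+B\omega=F_2,\\
&\p_zq=\vartheta,\qquad\nabla\cdot v+\p_z\omega=0,\qquad(v,\omega,\vartheta)|_{z=0,1}=0 .
\end{aligned}
\right.
\end{equation}
The usual energy estimate fails because of the term $U\omega$. In \cite{DG,LMY,LXY} the corresponding term is cancelled by means of a function on which the Prandtl operator returns the normal velocity. In \eqref{lin} such a function is supplied by the buoyancy. Accordingly, we define
\begin{equation}\label{aux}
\eta=-\vartheta/B,\qquad\lambda=v+U\eta .
\end{equation}
The pair $(-\p_z\eta,\lambda)$ is the analogue of the pair $(\mathcal U,\lambda)$ in \cite{LXY}. Both $\eta$ and $\lambda$ vanish on the walls, and a direct computation gives
\begin{equation}\label{auxeq}
\left\{
\begin{aligned}
&(\gamma+D)\lambda+f\lambda^\perp+\nabla q=\p_z\Sigma_1+G_1,\\
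&(\gamma+D)\eta-\omega=\p_z\Sigma_2+G_2,
\end{aligned}
\right.
\end{equation}
where
\begin{equation}\label{sig}
\begin{aligned}
\Sigma_2&=-\kappa B^{-1}\p_z\vartheta,& G_2&=-B^{-1}F_2+B^{-2}\big(\vartheta DB-\kappa(\p_zB)\p_z\vartheta\big),\\
\Sigma_1&=\p_zv+U\Sigma_2,& G_1&=F_1+UG_2-(\p_zU)\Sigma_2+(DU+fU^\perp)\eta .
\end{aligned}
\end{equation}

Let us explain on a model how \eqref{auxeq} will be used. This discussion is only a motivation. Take $u=Uz$ with $U$ and $B$ constant, $\kappa=1$, $\gamma=f=0$, no sources and no walls. With $P=D-\p_z^2$ we have $P\p_z\eta=-\nabla\cdot\lambda$ and $P\lambda=-\nabla q$, so that
\begin{equation}\label{toy}
P^2\p_z\eta=\Delta q,\qquad\p_zq=-B\eta .
\end{equation}
For the Prandtl equation the pressure is given, and two applications of $P$ lose one derivative. In \eqref{toy} they lose two, but with the sign of a wave equation. A wave with horizontal frequency $k$ and vertical frequency $\xi$ oscillates along the flow at the frequency $|\tau|=B^{1/2}|k|/|\xi|$, and it is damped at the rate $\xi^2$. The shear changes $\xi$, and with it the energy of the wave. The quantity that it preserves is the wave action of Bretherton--Garrett \cite{BG}, namely the energy divided by $|\tau|$. The same weight underlies Howard's substitution in \cite{Ho}.

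The weight $|\tau|^{-1}$ cannot be commuted with $\p_z^2$ near $\tau=0$. We truncate it at $|\tau|\sim|k|^{2/3}$, which is the scale of the viscous critical layer (cf.\ Hazel \cite{Ha}). With $\rho\sim|\tau|+|k|^{2/3}$, the truncation and the commutators produce errors of relative size $|U|(|k|/\rho)^2$. This can be as large as $|U||k|^{2/3}$, which by itself would only lead to the Gevrey class $3/2$. However, \eqref{toy} forces $|k|/\rho\lesssim|\xi|$. Hence the errors are bounded by $|U|$ times the vertical dissipation. Our task is to prove this with variable coefficients and up to the walls. We must also treat the horizontally divergence-free part of $\lambda$, which is not a wave.

Let $\Phi(t,y,z)$ be the horizontal flow, defined by $\p_t\Phi=u(t,\Phi,z)$ and $\Phi|_{t=0}=y$. A symbol $M(\tau,k)$, with $(\tau,k)\in\R\times\R^2$, acts on a function $h(t,x,z)$ as follows: we pass to $h(t,\Phi(t,y,z),z)$, apply the Fourier multiplier $M$ in $(t,y)$ for each $z$, and return to the variable $x$. We use the same letter for a symbol and its operator. These operators commute with each other and preserve the Dirichlet condition, and $D=i\tau$.

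\begin{definition}\label{defnorm}
Set $g=\max\{1,\gamma\}$ and $\rho=(g^6+\tau^6+|k|^4)^{1/6}$. We define
\[
\norm h_s=\norm{\rho^sh}_{L^2},\qquad
|h|_s=g^{1/2}\norm h_s+\norm{\nabla h}_{s-1},\qquad
\normm h=\norm{\p_zh}_{1/2}+g^{1/2}\norm h_{1/2}.
\]
The size of the coefficients is measured by
\[
K=\max_{|\alpha|\le n_0,\ j\le2}\norm{\langle t\rangle^2\p^\alpha\p_z^jV}_{L^\infty},
\]
where $n_0$ is an absolute integer fixed in Lemma \ref{lemcalc}.
\end{definition}

Theorem \ref{thmtame} will be deduced from the following estimate, in which no derivative is lost.

\begin{theorem}\label{thmbasic}
There are $\delta_0,\sigma,C>0$ and a nondecreasing function $c(\cdot)$, depending only on $\kappa,f,A$, such that the following holds. Suppose that $V\in X^\infty$ is admissible, $\gamma\ge-\sigma$ and $c(K)K\le\delta_0g^{1/2}$. Then any solution of \eqref{lin} with $W\in H^{\infty,3}$ and $\nabla q\in H^{\infty,1}$ satisfies
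\[
g^{1/2}\norm W_{-1/2}+\norm{\p_zW}_{-1/2}+g^{1/2}\norm\omega_{-3/2}\le Cg^{-1/2}\norm{(F_1,F_2)}_{-1/2}.
\]
\end{theorem}

The hypothesis on $K$ holds if $\gamma$ is large, and also if $V$ is small. The proof occupies Subsections \ref{subcalc}--\ref{subaction}. There, $C$ depends only on $\kappa,f,A$, and $K_*$ stands for a bound of the form $c(K)K$. The function $c$ is enlarged finitely many times, and its final value is the one in the theorem. We put
\[
\eps=\norm U_{L^\infty}+K_*g^{-1/2}\le2\delta_0,
\]
and we take $\delta_0$ as small as needed.

\subsection{Multipliers along the flow}\label{subcalc}

We write $M\in S^\mu$ if $|\p_\tau^i\p_k^\beta M|\le C_{i,\beta}\,\rho^{\mu-i-3|\beta|/2}$ for all $i,\beta$, uniformly in $g\ge1$. By homogeneity, $\rho^\mu\in S^\mu$, $\tau\in S^1$, $k_j\in S^{3/2}$, and $g^\mu\in S^\mu$ for $\mu\ge0$. We abbreviate $M_\tau=\p_\tau M$ and $M_{k_j}=\p_{k_j}M$. The notation $O_\mu$ stands for any scalar or matrix operator with $\norm{O_\mu h}_s\le K_*\norm h_{s+\mu}$. All indices $s,\mu$ below range over a fixed finite set. A \emph{coefficient} is a bounded function $a$ with $|\p^\alpha a|\le K_*$ for $1\le|\alpha|\le n_0-5$.

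\begin{lemma}\label{lemcalc}
If $n_0$ is large enough, then for $M\in S^\mu$ and any coefficient $a$,
\begin{gather}
\norm{Mh}_s\le C\norm h_{s+\mu},\qquad\norm{ah}_s\le(\norm a_{L^\infty}+K_*/g)\norm h_s,\label{c1}\\
|\ip h\phi|\le C\norm h_s\norm\phi_{-s},\qquad C^{-1}\norm{kh}_s\le\norm{\nabla h}_s\le C\norm{kh}_s,\label{c2}\\
[M,a]=O_{\mu-1},\qquad M^*=\overline M+O_{\mu-1},\qquad[\nabla,M]=O_{\mu-1}\nabla,\label{c3}\\
[\p_z,M]=-iU\cdot\nabla M_\tau+\sum_jO_0\,kM_{k_j}+O_{\mu-2}\,k .\label{c4}
\end{gather}
\end{lemma}

\begin{proof}
Let $J=\p_y\Phi$. By \eqref{adm}, $J^{\pm1}$ and $(\det J)^{\pm1}$ are bounded by absolute constants. Plancherel's theorem then gives the first bound in \eqref{c1}. Since $\langle t\rangle^{-2}$ is integrable, Gronwall's inequality bounds the $(t,y)$-derivatives of $\Phi-y$ and $\p_z\Phi$ of order less than $n_0$ by $K_*$.

We work in the variables $(t,y)$, with dual variable $\zeta=(\tau,k)$. Consider a bilinear Fourier multiplier $T(a,h)$ whose symbol, together with each of its derivatives, is $O(\langle\zeta'\rangle^n)$, where $\zeta'$ is the frequency of $a$. Then
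\begin{equation}\label{bil}
\norm{T(a,h)}_{L^2(\R^3)}\le C\norm a_{W^{n+4,\infty}(\R^3)}\norm h_{L^2(\R^3)} .
\end{equation}
Indeed, write $a=\sum_{l\in\mathbb Z^3}a_l$, with the spectrum of $a_l$ within distance $2$ of $l$ and $\norm{a_l}_{L^\infty}\le C\langle l\rangle^{-n-4}\norm a_{W^{n+4,\infty}}$. The operator $e^{-il\cdot(t,y)}T(a_l,\cdot)$ is pseudo-differential, and each derivative of its symbol is $O(\langle l\rangle^n\norm{a_l}_{L^\infty})$. By the Calder\'on--Vaillancourt theorem \cite{CV}, its $L^2$ norm obeys the same bound. Summing over $l$ gives \eqref{bil}.

Since $\rho\ge1$ is uniformly Lipschitz, $\rho(\zeta+\zeta')^s\le C\rho(\zeta)^s\langle\zeta'\rangle^{|s|}$. Expand $M(\zeta+\zeta')$ at $\zeta$ by Taylor's formula, with a remainder of order $i=1$ or $2$. The remainder is a sum of terms $\zeta'^\alpha m_\alpha(\zeta',\zeta)$ with $|\alpha|=i$. The symbol $\rho(\zeta+\zeta')^sm_\alpha(\zeta',\zeta)\rho(\zeta)^{-s-\mu+i}$ is of the type considered above, with a fixed $n$. Applying \eqref{bil} to the derivatives of $a$ of order $i$, we obtain
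\begin{equation}\label{tay}
[M,a]=O_{\mu-1},\qquad[M,a]=-i(Da)M_\tau-i\sum_j(\p_{y_j}a)M_{k_j}+O_{\mu-2} .
\end{equation}
This fixes $n_0$. The case $M=\rho^s$ and the inequality $\rho\ge g$ give the second bound in \eqref{c1}. Then \eqref{c2} and \eqref{c3} follow from
\[
dx=\det J\,dy,\qquad M^*=(\det J)^{-1}\overline M\det J,\qquad ik=\nabla_y=J^T\nabla .
\]

Finally, the vertical derivative at fixed $y$ commutes with $M$. It equals $\p_z+\mathbf e\cdot\nabla_y$, where $\mathbf e=J^{-1}\p_z\Phi$. Thus $[\p_z,M]=[M,\mathbf e]\cdot\nabla_y$. Differentiating the equation for $\Phi$ gives $D\mathbf e=J^{-1}U$, that is, $D\mathbf e\cdot\nabla_y=U\cdot\nabla$. Now \eqref{c4} follows from \eqref{tay}.
\end{proof}

We will use the following consequences without further mention:
\[
|h|_s\le C\norm h_{s+1/2},\quad|Mh|_s\le C|h|_{s+\mu},\quad|ah|_s\le C(\norm a_{L^\infty}+\eps)|h|_s,\quad\norm{Uh}_s\le\eps\norm h_s .
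\]
Since $kM_{k_j}\in S^\mu$, formula \eqref{c4} also gives
\begin{equation}\label{comz}
\norm{[\p_z,M]h}_s\le C\eps\big(\norm{kM_\tau h}_s+g^{1/2}\norm h_{s+\mu}\big)\le C\eps|h|_{s+\mu} .
\end{equation}
If the symbol $M$ depends on $z$, the same bound holds for $[\p_z,M]-(\p_zM)$.

The next lemma is a form of the Ne\v cas inequality. It needs no boundary condition, so it can be applied to the pressure.

\begin{lemma}\label{lemnecas}
If $h=h_0+\p_zh_1$ with $h,h_1\in H^{\infty,1}$, then
\[
\norm h_s\le C\big(\norm{h_0}_s+\norm{h_1}_{s+1/2}+\norm{\p_zh}_{s-1/2}\big).
\]
\end{lemma}

\begin{proof}
By \eqref{comz},
\[
\norm{[\p_z,\rho^s]h_1}_0\le C\eps\norm{h_1}_{s+1/2},\qquad\norm{[\p_z,\rho^s]h}_{-1/2}\le C\eps\norm h_s .
\]
Applying $\rho^s$ to the decomposition of $h$, we may therefore assume that $s=0$. Take $\psi\in C_c^\infty(-1,1)$ with $\psi(0)=0$ and $\psi'(0)=1$, and define the symbols
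\[
\chi_2=\rho^{-1/2}\big[\psi(z\rho^{1/2})+\psi((z-1)\rho^{1/2})\big],\qquad\chi_1=1-\p_z\chi_2 .
\]
Both vanish on the walls. Uniformly in $z$, we have $\chi_2\in S^{-1/2}$, $\chi_1\in S^0$ and $\p_z\chi_1\in S^{1/2}$. By \eqref{comz},
\[
h=\chi_1h+\p_z(\chi_2h)-\chi_2\p_zh+h_2,\qquad\norm{h_2}_0\le C\eps\norm h_0 .
\]
We take the product with $h$ and integrate by parts. This gives
\[
\norm h_0^2=\ip{h_0}{\chi_1h}-\ip{h_1}{\p_z(\chi_1h)}-\ip{\p_zh}{\chi_2h}-\ip h{\chi_2\p_zh}+\ip h{h_2} .
\]
Since $\norm{\p_z(\chi_1h)}_{-1/2}\le C(\norm h_0+\norm{\p_zh}_{-1/2})$, the lemma follows from \eqref{c2} and Young's inequality.
\end{proof}

\subsection{Hyperbolic estimate on the auxiliary functions}\label{subaux}

We first assume that $\gamma\ge0$. Set
\[
\cD=\norm{\p_zW}_{-1/2}+g^{1/2}\norm W_{-1/2},\qquad\cF=g^{-1/2}\norm{(F_1,F_2)}_{-1/2},\qquad\cE=\cD+\cF .
\]
By \eqref{aux}, \eqref{sig} and \eqref{c1},
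\begin{equation}\label{src}
\begin{gathered}
C^{-1}\cD\le\norm{\p_z(\lambda,\eta)}_{-1/2}+g^{1/2}\norm{(\lambda,\eta)}_{-1/2}\le C\cD,\\
\norm{\Sigma_1-\p_z\lambda}_{-1/2}+\norm{\Sigma_2-\kappa\p_z\eta}_{-1/2}\le C\eps\cD,\qquad
\norm{(G_1,G_2)}_{-1/2}\le Cg^{1/2}(\cF+\eps\cD).
\end{gathered}
\end{equation}
Hence, for test functions $\phi$ that vanish on the walls, \eqref{auxeq} gives
\begin{equation}\label{test}
|\ip{D\lambda+\nabla q}\phi|\le C\cE\normm\phi,\qquad|\ip{D\eta-\omega}\phi|\le C\cE\normm\phi .
\end{equation}
The following proposition is the rigorous form of the relation $|k|/\rho\lesssim|\xi|$.

\begin{proposition}\label{prpaux}
We have
\begin{equation}\label{hyp}
|\eta|_{-1/2}+\norm{\p_z\omega}_{-3/2}+|\omega|_{-3/2}+|\nabla q|_{-3/2}\le C\cE .
\end{equation}
Moreover, if $M\in S^\mu$ and $M_\tau\in\tau^2S^{\mu-3}$, then
\begin{equation}\label{goodcom}
\norm{[\p_z,M](\lambda,\eta)}_{-\mu-1/2}\le C\eps\cE .
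\end{equation}
\end{proposition}

\begin{proof}
Put
\[
\cA=\norm{\nabla\vartheta}_{-3/2}+\norm{\p_z\omega}_{-3/2},\qquad\cB=|\omega|_{-3/2}+|\nabla q|_{-3/2}.
\]
Since $\nabla\cdot\lambda=-\p_z\omega+\nabla\cdot(U\eta)$,
\begin{equation}\label{div}
|\eta|_{-1/2}+\norm{\nabla\cdot\lambda}_{-3/2}\le C(\cA+\cD).
\end{equation}

{\it Step 1. We show that $\cB\le C(\cA+\cE)$.} Write \eqref{auxeq} as
\begin{equation}\label{dec}
\nabla q=\big[G_1-f\lambda^\perp-(\gamma+D)\lambda\big]+\p_z\Sigma_1,\qquad
\omega=\big[(\gamma+D)\eta-G_2\big]-\p_z\Sigma_2 .
\end{equation}
Note that $\p_z\nabla q=\nabla\vartheta$ and $\p_z\omega=-\nabla\cdot v$, and that $\gamma+D\in S^1$. With $G=(G_1,G_2)$ and $\Sigma=(\Sigma_1,\Sigma_2)$, Lemma \ref{lemnecas} for $s=-3/2$ gives
\[
\norm{(\nabla q,\omega)}_{-3/2}\le C\big(\norm W_{-1/2}+\norm G_{-3/2}+\norm\Sigma_{-1}+\norm{\nabla W}_{-2}\big)\le Cg^{-1/2}\cE .
\]
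Next, take the divergence of the first identity in \eqref{dec} and the gradient of the second, and use Lemma \ref{lemnecas} for $s=-5/2$. Since $[\nabla,D]=O_0\nabla$, we find
\begin{align*}
\norm{(\Delta q,\nabla\omega)}_{-5/2}\le C\big(&\norm{(\nabla\cdot\lambda,\nabla\eta)}_{-3/2}+\norm{(\lambda,\eta,G)}_{-1}\\
&+\norm{\nabla\Sigma}_{-2}+\norm{(\Delta\vartheta,\nabla\p_z\omega)}_{-3}\big).
\end{align*}
By \eqref{src} and \eqref{div}, the right side is at most $C(\cA+\cE)$. Finally, apply the identity $\norm{\nabla h}_0^2=\norm{\nabla\cdot h}_0^2+\norm{\nabla^\perp\cdot h}_0^2$ to $h=\rho^{-5/2}\nabla q$. The commutators are absorbed by means of \eqref{c3}, and we get $\norm{\nabla^2q}_{-5/2}\le C\norm{\Delta q}_{-5/2}$. This proves the claim.

{\it Step 2. We prove \eqref{hyp}.} Let $\phi=\rho^{-3}\vartheta$. Since $\vartheta=\p_zq$ and $\phi$ vanishes on the walls,
\[
\ip{\nabla\vartheta}{\nabla\phi}=\ip{\Delta q}{\p_z\phi} .
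\]
By \eqref{c3}, the real part of the left side is at least $\frac12\norm{\nabla\vartheta}_{-3/2}^2$. By \eqref{comz}, the right side is bounded by
\[
C\norm{\Delta q}_{-5/2}\norm{\p_z\phi}_{5/2}\le C\cB(\cD+\eps\cA).
\]
Now let $\phi=\rho^{-3}\omega$. Incompressibility gives
\[
\ip{\p_z\omega}{\p_z\phi}=-\ip{\p_zv}{\nabla\phi} .
\]
The real part of the left side is at least $\frac12\norm{\p_z\omega}_{-3/2}^2-C\eps\cA\cB$, and the right side is bounded by $C\cD\cB$. Thus $\cA^2\le C\cB(\cD+\eps\cA)$. Together with Step 1, this yields $\cA+\cB\le C\cE$ for small $\eps$. In view of \eqref{div}, we obtain \eqref{hyp}.

{\it Step 3. We prove \eqref{goodcom}.} For $\eta$, it follows from \eqref{comz} and \eqref{hyp}. We have no bound for $|\lambda|_{-1/2}$, because \eqref{div} controls only the divergence of $\lambda$. However, by the first inequality in \eqref{comz}, it suffices to prove that
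\[
\cZ:=\norm{\tau^2k\lambda}_{-7/2}\le C\cE .
\]
Let $L_j=\tau k_j\rho^{-7/2}\in S^{-1}$, so that $\cZ^2=\sum_j\norm{L_jD\lambda}_0^2$. In \eqref{test} we choose
\[
\phi=\sum_jL_j^2D\lambda=i\tau^3|k|^2\rho^{-7}\lambda .
\]
The last symbol lies in $S^{-1}$, and its $\tau$-derivative lies in $\tau^2S^{-4}$. Hence $\normm\phi\le C(\cD+\eps\cZ)$ by \eqref{comz}. On the other hand, \eqref{c3} gives
\[
\ip{D\lambda+\nabla q}\phi=\cZ^2+\sum_j\ip{L_j\nabla q+O_{-2}(D\lambda+\nabla q)}{L_jD\lambda} .
\]
The sum is bounded by $C(|\nabla q|_{-3/2}+\cD)\cZ\le C\cE\cZ$. Therefore $\cZ^2\le C\cE(\cE+\cZ)$, which finishes the proof.
\end{proof}

\subsection{Estimate on the wave action}\label{subaction}

\begin{proof}[\bf Proof of Theorem \ref{thmbasic}]
We keep the assumption $\gamma\ge0$ until the last step. We write $a\simeq b$ if $|a-b|\le C\eps\cE^2$. By Proposition \ref{prpaux},
\[
\norm{(\lambda,\eta)}_{-1/2}+\norm{(\nabla q,\omega)}_{-3/2}\le Cg^{-1/2}\cE .
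\]
So, if $h,h'$ are components of $(\lambda,\eta)$ and $H,H'$ are components of $(\nabla q,\omega)$, then
\begin{equation}\label{negl}
\ip{O_{-1}h}{h'}\simeq0,\qquad\ip{O_{-2}h}H\simeq\ip{O_{-2}H}h\simeq0,\qquad\ip{O_{-3}H}{H'}\simeq0 .
\end{equation}
Together with \eqref{c3}, this allows us to move multipliers and coefficients within the products below. We use the symbols
\[
M=\rho^{-1},\qquad\widetilde M=-\tau M_\tau=\tau^6\rho^{-7} .
\]
Both satisfy the assumption of \eqref{goodcom} with $\mu=-1$.

{\it Step 1. The pressure identity.} Since $(v,\omega)$ is divergence free and $\omega$ vanishes on the walls,
\[
\ip{\nabla Mq}v+\ip{\p_zMq}\omega=0 .
\]
We commute the derivatives with $M$ by \eqref{c3} and \eqref{c4}. The resulting identity contains only $\nabla q$ and $\p_zq=\vartheta$. If $q\notin L^2$, it is justified by first removing from $q$ the horizontal frequencies below $1/n$ and then letting $n\to\infty$. Since $M_{k_j}\in k_jS^{-4}$, the second term in \eqref{c4} contributes at most
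\[
K_*\norm{\nabla^2q}_{-5/2}\norm\omega_{-3/2}+K_*\norm{\nabla q}_{-5/2}\norm\omega_{-3/2}\le C\eps\cE^2 .
\]
The other remainders are covered by \eqref{negl}. Inserting $v=\lambda-U\eta$ and $\vartheta=-B\eta$, we arrive at
\begin{equation}\label{id}
-\ip{\nabla q}{M\lambda}+\ip{BM\eta}\omega\simeq I_1+I_2,
\end{equation}
where
\[
I_1=-\ip{\nabla q}{UM\eta},\qquad I_2=\ip{\nabla q}{iUM_\tau\omega} .
\]

{\it Step 2. The cancellation.} Neither $I_1$ nor $I_2$ is controlled by the preceding estimates, but their sum is. Consider
\[
\phi_1=iUM_\tau\omega,\qquad\phi_2=U\cdot\widetilde M\lambda,\qquad\phi_3=U\widetilde M\eta .
\]
These functions vanish on the walls, and
\begin{equation}\label{phis}
\normm{\phi_1}+\normm{\phi_2}+\normm{\phi_3}\le C\eps\cE .
\end{equation}
Indeed, $\normm{Uh}\le C\eps\normm h$ for any $h$. Moreover, $\normm{M_\tau\omega}\le C(\norm{\p_z\omega}_{-3/2}+|\omega|_{-3/2})\le C\cE$ by \eqref{comz} and \eqref{hyp}, and $\normm{\widetilde M(\lambda,\eta)}\le C\cE$ by \eqref{goodcom}.

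We now apply \eqref{test} to $\phi_1$, $\phi_2$ and $\phi_3$ in turn. Between two applications we use $D=i\tau$ and \eqref{negl}. By \eqref{phis}, this gives
\[
I_2=\ip{\nabla q}{\phi_1}\simeq-\ip{D\lambda}{\phi_1}\simeq\ip{\phi_2}\omega\simeq\ip{\phi_2}{D\eta}\simeq-\ip{D\lambda}{\phi_3}\simeq\ip{\nabla q}{\phi_3} .
\]
Hence $I_1+I_2\simeq-\ip{\nabla q}{U(M-\widetilde M)\eta}$. The point of the choice of $M$ is that
\[
M-\widetilde M=(g^6+|k|^4)\rho^{-7}=gM_1+\sum_jk_jM_2k_j,
\]
with $M_1=g^5\rho^{-7}\in S^{-2}$ and $M_2=|k|^2\rho^{-7}\in S^{-4}$. Moving one factor $k_j$ onto $\nabla q$ by \eqref{c3}, we get
\begin{align*}
|\ip{\nabla q}{U(M-\widetilde M)\eta}|&\le C\eps g\norm{\nabla q}_{-3/2}\norm\eta_{-1/2}
+\big(C\eps\norm{k\nabla q}_{-5/2}+K_*\norm{\nabla q}_{-2}\big)\norm{k\eta}_{-3/2}\\
&\le C\eps|\nabla q|_{-3/2}|\eta|_{-1/2} .
\end{align*}
By \eqref{hyp}, we conclude that $I_1+I_2\simeq0$.

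{\it Step 3. The dissipation.} We compute the left side of \eqref{id} from \eqref{auxeq}. First,
\[
-\ip{\nabla q}{M\lambda}=\ip{(\gamma+D)\lambda+f\lambda^\perp}{M\lambda}+\ip{\Sigma_1}{\p_zM\lambda}-\ip{G_1}{M\lambda} .
\]
Since $M$ is real, \eqref{negl} gives $\mathrm{Re}\ip{D\lambda+f\lambda^\perp}{M\lambda}\simeq0$. By \eqref{src}, \eqref{goodcom} and \eqref{c3},
\[
\gamma\ip\lambda{M\lambda}\simeq\gamma\norm\lambda_{-1/2}^2,\qquad
\ip{\Sigma_1}{\p_zM\lambda}\simeq\ip{\p_z\lambda}{M\p_z\lambda}\simeq\norm{\p_z\lambda}_{-1/2}^2 .
\]
In the same way, the second equation in \eqref{auxeq} gives
\[
\mathrm{Re}\ip\omega{BM\eta}\simeq\gamma\norm{B^{1/2}\rho^{-1/2}\eta}_0^2+\kappa\norm{B^{1/2}\rho^{-1/2}\p_z\eta}_0^2-\mathrm{Re}\ip{G_2}{BM\eta} .
\]
The two terms containing $G_1$ and $G_2$ are bounded by $C(\cF+\eps\cD)\cD$. Thus \eqref{id} and Step 2 imply
\[
\gamma\norm{(\lambda,\eta)}_{-1/2}^2+\norm{\p_z(\lambda,\eta)}_{-1/2}^2\le C\cF\cD+C\eps\cE^2 .
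\]
When $\gamma<1$, the damping comes from Poincar\'e's inequality. Applied to $\rho^{-1/2}(\lambda,\eta)$ and combined with \eqref{goodcom}, it gives
\[
\norm{(\lambda,\eta)}_{-1/2}\le\norm{\p_z(\lambda,\eta)}_{-1/2}+C\eps\cE .
\]
Consequently $\cD^2\le C\cF\cD+C\eps(\cD+\cF)^2$, and $\cD\le C\cF$ if $\delta_0$ is small. With \eqref{hyp}, this proves the theorem for $\gamma\ge0$. For $-\sigma\le\gamma<0$, we move $\gamma W$ to the right side of \eqref{lin} and use the case $\gamma=0$. The new term is absorbed if $\sigma$ is small. We also require $\sigma\le\min\{1,\kappa\}$.
\end{proof}

\subsection{Estimate on higher derivatives}\label{subhigh}

From now on $\delta_0$, $\sigma$ and $c(\cdot)$ are fixed, and $K_*=c(K)K$. We take $r=n_0+12$, so that $K\le C\norm V_{X^r}$. For $W=(v,\vartheta)\in X^\infty$ we put $\omega=-\int_0^z\nabla\cdot v\,d\tilde z$ and
\[
\cL_VW=(\p_t+\Lambda)W+\Pi\big(u\cdot\nabla W+\omega\p_zV\big).
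\]
The equation $\cL_VW=\Pi F$ means that $e^{-\gamma t}W$ solves \eqref{lin} with source $e^{-\gamma t}F$, for some $q$. Note that
\begin{equation}\label{rel}
\cP(V)=\cL_VV,\qquad\cP'(V)W=\cL_VW+\Pi\big(v\cdot\nabla V+w\p_zW\big).
\end{equation}
Since $\cP$ is quadratic, we also have
\begin{equation}\label{mid}
\cP(V)-\cP(V')=\cP'\big(\tfrac12(V+V')\big)(V-V').
\end{equation}

We record two elementary bounds. For $j=0,1$,
\begin{align}
\norm{\cQ(V,W)}_{H^{m,j}}&\le C_m\big(\norm V_{H^{3,j+1}}\norm W_{H^{m+1,j+1}}+\norm V_{H^{m+1,j+1}}\norm W_{H^{3,j+1}}\big),\label{prod}\\
\norm W_{H^{m,j+2}}&\le C_m\big(\norm{(\p_t+\Lambda)W}_{H^{m,j}}+\norm W_{H^{m+1,j}}\big).\label{ell}
\end{align}
The first is the usual product estimate. For the second, observe that $\p_z^2v$ differs from its projection by a function of $(t,x)$ only. This function is estimated by integrating against a fixed bump function of $z$. Both bounds remain valid on time intervals, and with the weight $e^{\sigma t}$ for functions supported in $t\ge-1$.

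The next lemma converts Theorem \ref{thmbasic} into an estimate for the standard norms
\[
N_m(W)=\sum_{|\alpha|\le m}\norm{e^{-\gamma t}\p^\alpha W}_{H^{0,1}} .
\]

\begin{lemma}\label{lemhigh}
Let $V\in X^\infty$ be admissible, $W\in X^\infty$ and $\gamma\ge-\sigma$. Suppose that
\[
\cL_V\p^\alpha W=\Pi(F_\alpha+R_\alpha)\qquad\text{for }|\alpha|\le m+1,
\]
where each component of $R_\alpha$ is a sum of at most $C_m$ products $\pm ah$ of the following kind:
\begin{itemize}
\item $a$ is a component of $\p^{\beta'}(V,\p_zV,w)$ with $|\beta'|\le3$;
\item $h$ is a component of $\p^\beta(W,\p_zW)$ with $|\beta|\le|\alpha|$, or $h=\p^\beta\omega$ with $|\beta|<|\alpha|$.
\end{itemize}
There is $c_m>0$ such that, if $K_*g^{-1/2}\le c_m$, then
\[
N_m(W)\le C_m\,g^{m+1}\sum_{|\alpha|\le m+1}\norm{e^{-\gamma t}F_\alpha}_{L^2} .
\]
\end{lemma}

\begin{proof}
Write $\norm h_{s,\gamma}=\norm{e^{-\gamma t}h}_s$. Since $\rho\le C(g+|\tau|+|k|)$ and $|u|\le1$,
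\begin{equation}\label{up}
\norm h_{s+1,\gamma}\le C\big(g\norm h_{s,\gamma}+\norm{\p h}_{s,\gamma}\big).
\end{equation}
Consider
\[
\mathcal N=\sum_{|\alpha|\le m+1}g^{m+1-|\alpha|}\big(\norm{\p^\alpha(W,\p_zW)}_{-1/2,\gamma}+\norm{\p^\alpha\omega}_{-3/2,\gamma}\big).
\]
By \eqref{c1}, and by \eqref{up} with $s=-3/2$ for the terms containing $\omega$,
\[
\sum_{|\alpha|\le m+1}g^{m+1-|\alpha|}\norm{R_\alpha}_{-1/2,\gamma}\le C_mK_*\mathcal N .
\]
So Theorem \ref{thmbasic} gives
\[
\mathcal N\le Cg^{m+1}\sum_{|\alpha|\le m+1}\norm{F_\alpha}_{0,\gamma}+C_mK_*g^{-1/2}\mathcal N .
\]
The last term is absorbed if $c_m$ is small. Finally, $N_m(W)\le C_m\mathcal N$ by \eqref{up} with $s=-1/2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmtame}]
In Steps 1 and 2 we assume that $K_*g^{-1/2}\le\min_{j\le m}c_j$. The constants there may depend on $m$, $K_0$ and $\gamma$.

{\it Step 1. The linearized equation.} Let $F=\cP'(V)W$. Apply $\p^\alpha$, with $|\alpha|\le m+1$, to the second identity in \eqref{rel}. Besides $\cL_V\p^\alpha W$, Leibniz's formula produces the terms
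\begin{gather*}
\p^\beta u\cdot\nabla\p^{\alpha-\beta}W,\quad(\p^{\alpha-\beta}\omega)\,\p^\beta\p_zV\qquad(0\ne\beta\le\alpha),\\
\p^{\alpha-\beta}v\cdot\nabla\p^\beta V,\quad(\p^\beta w)\,\p_z\p^{\alpha-\beta}W\qquad(\beta\le\alpha).
\end{gather*}
Those with $|\beta|\le2$ are allowed in $R_\alpha$. We put the others, which occur only for $m\ge2$, in $F_\alpha$ together with $\p^\alpha F$. If $|\beta|=j\ge3$, we bound the factor coming from $V$ in $L^\infty$. By interpolation, the weighted $L^2$ norm of the product is then at most
\[
C\norm V_{X^{j+3}}N_{m+2-j}(W)\le C\big(\norm V_{X^6}N_{m-1}(W)+\norm V_{X^{m+5}}N_0(W)\big).
\]
Lemma \ref{lemhigh} and induction on $m$ give
\begin{equation}\label{t1}
N_m(W)\le C\big(\norm{e^{-\gamma t}F}_{H^{m+1,0}}+\norm V_{X^{m+5}}\norm{e^{-\gamma t}F}_{H^{1,0}}\big).
\end{equation}

{\it Step 2. The nonlinear equation.} Apply $\p^\alpha$ to $\cL_VV=\cP(V)$. The commutator consists of the terms $\p^\beta u\cdot\nabla\p^{\alpha-\beta}V$ and $(\p^{\alpha-\beta}w)\p^\beta\p_zV$ with $\beta\ne0$. If $|\beta|\le2$ or $|\alpha-\beta|\le2$, such a term is allowed in $R_\alpha$ for $W=V$, with the factor of low order as $a$. Each remaining term is bounded in $L^2_z$ by
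\[
C\norm{\p^iV}_{H^1_z}\norm{\p^jV}_{H^1_z},\qquad i,j\ge3,\quad i+j\le m+2 .
\]
By the Gagliardo--Nirenberg inequality on unit time intervals, its weighted $L^2$ norm is at most $C\norm V_{X^5}N_{m-1}(V)$. Lemma \ref{lemhigh} and induction give
\begin{equation}\label{t2}
N_m(V)\le C\norm{e^{-\gamma t}\cP(V)}_{H^{m+1,0}} .
\end{equation}

{\it Step 3. Exponential decay.} Let $\chi(t)=\chi_0(t-T_1)$, where $\chi_0$ increases smoothly from $0$ on $(-\infty,0]$ to $1$ on $[1,+\infty)$. The function $\chi V$ is admissible. Since $\norm V_{X^r}\le K_0$, its constant $K$ tends to $0$ as $T_1\to\infty$, uniformly in $V$. We fix $T_1=T_1(m,K_0)$ so that Steps 1 and 2 apply to $\chi V$ with $\gamma=-\sigma$. The differences
\begin{align*}
\cP'(\chi V)(\chi W)-\chi\cP'(V)W&=\chi'W+(\chi^2-\chi)\big(\cQ(V,W)+\cQ(W,V)\big),\\
\cP(\chi V)-\chi\cP(V)&=\chi'V+(\chi^2-\chi)\cQ(V,V)
\end{align*}
are supported in $T_1\le t\le T_1+1$. By \eqref{prod}, they are controlled in $H^{m+1,0}$ by the norms of $W$ and $V$ in $H^{j,1}(-1,T_1+1)$ for $j=3$ and $j=m+2$. These norms are in turn bounded by \eqref{t1} and \eqref{t2}, applied to $V$ itself with a large $\gamma=\gamma(m,K_0)$. Altogether,
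\begin{align*}
\norm{e^{\sigma t}W}_{H^{m,1}}&\le C\big(\norm{\cP'(V)W}_{Y^{m+3}}+\norm V_{X^{m+7}}\norm{\cP'(V)W}_{Y^4}\big),\\
\norm{e^{\sigma t}V}_{H^{m,1}}&\le C\norm{\cP(V)}_{Y^{m+3}} .
\end{align*}
We recover the second and third vertical derivatives from \eqref{prod} and \eqref{ell}, first with $j=0$ and then with $j=1$. This costs two more derivatives in $(t,x)$, and it proves \eqref{tame} and \eqref{nonl}.

{\it Step 4. Causality.} Let $V,V'$ be as in the last assertion of the theorem, and set $F=\cP(V)-\cP(V')$. Their midpoint is admissible. The case $m=0$ of Step 1 extends by density to functions in $X^r$. So \eqref{mid} and Lemma \ref{lemhigh} give, for all large $\gamma$,
\[
\norm{e^{-\gamma t}(V-V')}_{L^2}\le C\gamma\sum_{|\alpha|\le1}\norm{e^{-\gamma t}\p^\alpha F}_{L^2}\le C\gamma e^{-\gamma T}\norm F_{H^{1,0}},
\]
with $C$ independent of $\gamma$. Letting $\gamma\to+\infty$, we find that $V=V'$ for $t<T$.
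\end{proof}

\section{Existence and uniqueness}\label{secex}

The norms in Theorem \ref{thmbasic} depend on the velocity, and the cancellation in its proof requires $U$ to be exactly the shear of that velocity. For this reason existence does not follow from a routine regularization, and we give the construction in full.

\subsection{The linearized problem}

\begin{proposition}\label{prplin}
If $V\in X^\infty$ is admissible, then $\cP'(V):X^\infty\to Y^\infty$ is bijective.
\end{proposition}

\begin{proof}
Injectivity follows from \eqref{tame}. For surjectivity, we may assume that $V$ vanishes for $t\ge T_1$ and that its spectrum in $x$ lies in a ball of radius $\xi_1$. Indeed, such functions are dense in $X^\infty$, and \eqref{tame} allows us to pass to weak limits. By \eqref{tame} again, it suffices to show that for each $m$ the closure $\mathcal R$ of $\cP'(V)X^\infty$ in $Y^m$ is all of $Y^m$. We argue as in Holmgren's theorem. Let $Y^m_{t_0}$ be the subspace of functions supported in $t\ge t_0$. Its elements that belong to $Y^\infty$ and have bounded spectrum in $x$ are dense in it.

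Write $\cP'(V)=\cL_0+\cL_1$ with $\cL_0=\p_t+\Lambda$. On functions with a given bounded spectrum, $\Lambda$ is the self-adjoint operator associated with the form $\int(|\p_zv|^2+\kappa|\p_z\vartheta|^2)$, plus a bounded skew-adjoint operator. Hence, by the standard parabolic theory and \eqref{ell}, $\cL_0^{-1}$ maps such functions from $Y^\infty$ to $X^\infty$. It preserves the spectrum and the support condition $t\ge t_0$. In particular $Y^m_{T_1}\subset\mathcal R$.

For functions supported in $t\ge t_0$ and for $\gamma\ge1$, set $[h]_\gamma=\sum_{|\alpha|\le m+3}\norm{e^{-\gamma(t-t_0)}\p^\alpha h}_{L^2}$. If the spectrum of $W$ lies in the ball of radius $\xi$, the energy identity and Leibniz's formula give
\[
\gamma[W]_\gamma+\gamma^{1/2}[\p_zW]_\gamma\le C[\cL_0W]_\gamma,\qquad
[\cL_1W]_\gamma\le C\big((1+\xi)[W]_\gamma+[\p_zW]_\gamma\big).
\]
Here $C$ depends on $V$ and $m$, but not on $\gamma,\xi,t_0$. Let $F\in Y^\infty\cap Y^m_{t_0}$ have its spectrum in the ball of radius $\xi_0$, and put
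\[
F_j=(-\cL_1\cL_0^{-1})^jF,\qquad W_j=\cL_0^{-1}F_j .
\]
The spectrum of $F_j$ lies in the ball of radius $\xi_0+j\xi_1$. Choose $\gamma_j=C_1(1+\xi_0+j\xi_1)$ with $C_1=C_1(V,m)$ large. Then $[F_{i+1}]_{\gamma_j}\le e^{-2}[F_i]_{\gamma_j}$ for all $i<j$. With $d=(2C_1\xi_1)^{-1}$, it follows that
\[
\norm{W_j}_{H^{m+3,1}(-\infty,t_0+2d)}\le Ce^{2d\gamma_j-2j}\norm F_{H^{m+3,0}}\le C_Fe^{-j} .
\]
So $W=\sum_jW_j$ solves $\cP'(V)W=F$ for $t<t_0+2d$. By \eqref{prod} and \eqref{ell}, it is of class $H^{m+1,3}$ there. Take a cutoff $\chi(t)$ that equals $1$ for $t\le t_0+d$ and is supported in $t<t_0+2d$. Then $\chi W\in X^{m+1}$, and
\[
\cP'(V)(\chi W)\in\mathcal R,\qquad F-\cP'(V)(\chi W)\in Y^m_{t_0+d} .
\]
Thus $Y^m_{t_0+d}\subset\mathcal R$ implies $Y^m_{t_0}\subset\mathcal R$. Since $d$ does not depend on $F$ or $t_0$, finitely many steps give $\mathcal R=Y^m$.
\end{proof}

\subsection{The nonlinear problem with a source}

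We use Newton's method with smoothing, following Moser \cite{Mo} and Saint Raymond \cite{SR}. Set
\[
l=2r+3,\qquad m_1=4l+3r+3=m_0-3 .
\]

\begin{proposition}\label{prpnm}
For any $K_0\ge1$ and $d_0\in(0,1]$ there is $\delta>0$ with the following property. Suppose that $\norm{V^a}_{X^{m_1}}<K_0$, and that the ball of $X^r$ with center $V^a$ and radius $2d_0$ consists of admissible functions. Let $F\in Y^m$ with $m\ge m_1$ satisfy
\[
\norm{F-\cP(V^a)}_{Y^{m_1-1}}<\delta .
\]
Then there is $V\in X^{m-r}$ such that
\[
\cP(V)=F,\qquad\norm{V-V^a}_{X^{2r+1}}\le d_0,\qquad\norm V_{X^{m-r}}\le C_{m,K_0}\norm F_{Y^m} .
\]
Any two admissible functions $V,V'$ with norms at most $K_0+1$ in $X^{2r+1}$ satisfy
\begin{equation}\label{lipF}
\norm{V-V'}_{X^r}\le C_{K_0}\norm{\cP(V)-\cP(V')}_{Y^{2r}} .
\end{equation}
\end{proposition}

\begin{proof}
Estimate \eqref{lipF} follows from \eqref{mid}, \eqref{tame} and density. For the existence part, it suffices to treat $V^a\in X^\infty$ and $F\in Y^\infty$, assuming admissibility only in the ball of radius $d_0$, and to find a solution $V\in X^\infty$ with $\norm{V-V^a}_{X^{2r+1}}\le d_0/2$. In the general case we then replace $V^a$ by a nearby smooth function and approximate $F$ in $Y^m$. The corresponding solutions converge by \eqref{lipF}, and they are bounded in $X^{m-r}$ by \eqref{nonl}.

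Let $\varphi$ be a Schwartz function of $(t,x)$, supported in $t\ge0$, with integral $1$ and with all higher moments equal to zero. In the variable $t$, such a function is obtained by averaging dilates of the one in \cite[Chapter VI, \S3.2]{St}. Let $\Theta_j=\Theta_0^{(3/2)^j}$ with $\Theta_0\ge2$, and define
\[
\cS_jh=e^{-\sigma t}\big[\Theta_j^3\varphi(\Theta_j\,\cdot)*(e^{\sigma t}h)\big].
\]
These operators preserve the conditions defining $X^m$, and
\[
\norm{\cS_jh}_{X^{m+n}}\le C_{m,n}\Theta_j^n\norm h_{X^m},\qquad\norm{(1-\cS_j)h}_{X^m}\le C_{m,n}\Theta_j^{-n}\norm h_{X^{m+n}} .
\]
Starting from $V^0=V^a$, we use Proposition \ref{prplin} to define
\[
e_j=F-\cP(V^j),\qquad W_j=\cP'(V^j)^{-1}e_j,\qquad V^{j+1}=V^j+\cS_jW_j .
\]
We take $\delta=\Theta_0^{-2l}$ and prove by induction that, for $\Theta_0=\Theta_0(K_0,d_0)$ large,
\begin{equation}\label{ind}
\norm{V^j-V^a}_{X^{2r+1}}\le d_0/2,\qquad\norm{e_j}_{Y^{2r}}\le\Theta_j^{-2l} .
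\end{equation}

Assume \eqref{ind} up to the index $j$. By \eqref{tame}, we have $\norm{W_i}_{X^r}\le C\Theta_i^{-2l}$ for $i\le j$. Hence
\begin{equation}\label{inc}
\norm{V^{i+1}-V^i}_{X^{2r+1}}\le C\Theta_i^{r+1-2l} .
\end{equation}
This gives the first bound in \eqref{ind} for $j+1$. Next, for $m\ge2r+1$, \eqref{tame} and \eqref{prod} yield
\[
\norm{W_i}_{X^{m-r-1}}\le C_m(1+\norm{V^i}_{X^m}),\qquad1+\norm{V^{i+1}}_{X^m}\le C_m\Theta_i^{r+1}(1+\norm{V^i}_{X^m}).
\]
Since $\prod_{n<i}\Theta_n\le\Theta_i^2$, and since $C_m^i/\Theta_i$ is bounded uniformly in $i$ and $\Theta_0$, we deduce that
\begin{equation}\label{high}
\norm{V^i}_{X^m}\le C_m'\Theta_i^l\quad(i\le j+1),\qquad\norm{W_j}_{X^{m-r-1}}\le C_m'\Theta_j^l .
\end{equation}
Here $C_m'$ depends on $\norm{V^a}_{X^m}$ and $\norm F_{Y^{m-1}}$, but not on $\Theta_0$. For $m=m_1$ it depends only on $K_0$. Finally,
\[
e_{j+1}=\cP'(V^j)(1-\cS_j)W_j-\cQ(\cS_jW_j,\cS_jW_j).
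\]
So \eqref{inc}, and \eqref{high} with $m=m_1$, give
\[
\norm{e_{j+1}}_{Y^{2r}}\le C\Theta_j^{l-(m_1-3r-2)}+C\Theta_j^{2r+2-4l}=2C\Theta_j^{-3l-1}\le\Theta_{j+1}^{-2l} .
\]
This proves \eqref{ind}. Interpolating between \eqref{inc} and the bound \eqref{high} in $X^{2m}$, we obtain
\[
\norm{V^{j+1}-V^j}_{X^m}^2\le C_m\Theta_j^{r+1-2l}\Theta_j^{3l/2}=C_m\Theta_j^{-1/2} .
\]
Therefore $V^j$ converges in every $X^m$, and the limit solves $\cP(V)=F$.
\end{proof}

\begin{remark}
Proposition \ref{prpnm} with $V^a=0$ solves the forced problem for every small source, with no compatibility condition. It also provides many compatible data. Let $W\in X^\infty$ be any function with $(\p_t+\Lambda)W=0$ for $t>0$. For small $a$, the solution of $\cP(V)=a(\p_t+\Lambda)W$ equals $aW+O(a^2)$ in $X^r$ by \eqref{lipF}, and its values at positive times are compatible to all orders.
\end{remark}

\subsection{Proof of the main results}

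Fix $\chi\in C_c^\infty(-1,1)$ with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$.

{\it Step 1. Lifting of the data.} Let $V_0\in Z^m$ be compatible. For $j\le m-3$, the function $V^{[j]}$ belongs to $H^{m-j-2}(\R^2;H^3(0,1))$, is invariant under $\Pi$, and vanishes on the walls. Using the Fourier transform in $x$, define
\[
\widehat{V^\sharp}(t,k,z)=\sum_{j=0}^{m-3}\frac{t^j}{j!}\,\chi\big(n_jt\langle k\rangle\big)\widehat{V^{[j]}}(k,z),\qquad n_j\ge1 .
\]
Then $V^\sharp\in X^{m-2}$ and $\p_t^jV^\sharp(0)=V^{[j]}$ for $j\le m-3$. We take $n_j=1$ for $j\le m_0-3$. Each of the other terms tends to $0$ in $X^{m_0-2}$ as $n_j\to\infty$. We can therefore arrange that
\[
\norm{V^\sharp}_{X^{m_1+1}}\le C\norm{V_0}_{Z^{m_0}},
\]
with $C$ depending only on $\kappa,f,A$ and an upper bound for $\norm{V_0}_{Z^{m_0}}$. For $T_0\in(0,1]$, set
\[
V^a=\chi(t/T_0)V^\sharp,\qquad E=\cP(V^a)\in Y^{m-3},\qquad E^+=\mathbf 1_{\{t>0\}}E .
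\]
By Definition \ref{defdata}, $\p_t^jE(0)=0$ for $j\le m-4$. Hence $E^+\in Y^{m-3}$.

{\it Step 2. Existence in Theorem \ref{thmloc}.} Take $R_0=4A/\delta_0^2$. Then \eqref{ri} gives $|\p_zu_0|\le\delta_0/2$. Since $\p_t\p_zV^\sharp$ and $\nabla V^\sharp$ are bounded, $V^a$ satisfies \eqref{adm} with a fixed margin once $T_0$ is small. Thus $V^a$ satisfies the hypotheses of Proposition \ref{prpnm}, and $T_0,K_0,d_0$ depend only on $\kappa,f,A$ and the bound for $\norm{V_0}_{Z^{m_0}}$. Put
\[
F=E-\chi\big(t/(2T)\big)E^+\in Y^{m-3} .
\]
Since $E^+$ vanishes for $t<0$, Poincar\'e's inequality in time gives
\[
\norm{F-\cP(V^a)}_{Y^{m_1-1}}\le CT\norm{E^+}_{Y^{m_1}}<\delta
\]
for small $T$. Proposition \ref{prpnm} yields an admissible $V\in X^{m-r-3}$ with $\cP(V)=F$. For $t<0$ we have $F=\cP(V^a)$, so $V=V^a$ there by Theorem \ref{thmtame}. In particular $V(0)=V_0$. Since $F=0$ for $0<t<T$, the function $V$ solves \eqref{main} on $(0,T)$.

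{\it Step 3. Existence in Theorem \ref{thmglob}.} Take $A=1$, $T_0=1$ and $F=E-E^+$. Then $F$ vanishes for $t>0$, and $\norm F_{Y^{m_1}}\le C\norm{V_0}_{Z^{m_0}}$. If $\eps_0$ is small, $V^a$ is admissible and Proposition \ref{prpnm} applies with the center $0$ in place of $V^a$. It yields an admissible $V\in X^{m-r-3}$ with $\cP(V)=F$. As before, $V=V^a$ for $t<0$, so $V$ solves \eqref{main} for all $t>0$. By \eqref{lipF}, $V$ is also the solution given by Proposition \ref{prpnm} at the index $m_1$. Hence
\[
\norm V_{X^{m_1-r}}\le C\norm F_{Y^{m_1}}\le C\norm{V_0}_{Z^{m_0}} .
\]

{\it Step 4. Uniqueness.} Let $V$ be one of the solutions just constructed, and let $V'\in H^{r,3}(0,T)$ be any solution with the same datum. By the equation, their time derivatives of order less than $r$ agree at $t=0$. So $W=V'-V$, extended by zero to $t<0$, belongs to $H^{r,3}(-\infty,T)$. Let $T_1\ge0$ be the largest time up to which $W$ vanishes, and suppose that $T_1<T$. By Poincar\'e's inequality in time,
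\[
W_d=\chi\big((t-T_1)/d\big)W\longrightarrow0\quad\text{in }X^r\quad\text{as }d\to0 .
\]
Hence $V+W_d$ is admissible for small $d$. Since $\cP(V+W_d)=\cP(V)$ for $t<T_1+d/2$, Theorem \ref{thmtame} shows that $W$ vanishes up to the time $T_1+d/2$. This contradiction proves that $V'=V$.

{\it Step 5. Dependence on the data.} By uniqueness, we may carry out the construction with $m=m_0$, and with the same $T_0$ and $T$ for both data. The source $F$ in Steps 2 and 3 is then obtained from $V_0$ by bounded linear and bilinear operations. So the map $V_0\mapsto F\in Y^{m_1}$ is Lipschitz on bounded sets of compatible data in $Z^{m_0}$, and \eqref{lip} follows from \eqref{lipF}. This completes the proof of Theorems \ref{thmloc} and \ref{thmglob}. \qed

\end{document}
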